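\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\f}[2]{\frac{#1}{#2}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Var}{\mathop{\mathrm{Var}}}
\newcommand{\bH}{\overline{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Pb}{\mathbb{P}}
\def\d{\partial}
\def\e{\epsilon}
\def\g{\gamma}
\def\k{\kappa}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\vp{\varphi}

\begin{document}

\title{KPZ scaling for growth equations with general nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\d_th=\d_x^2h+H(\d_xh)+\d_x^\g\xi_\rho$ on the line, where $\xi_\rho$ is a space-time white noise smoothed in space at a fixed scale and $H$ is a Lipschitz function such as $\sqrt{1+q^2}$. There is no Cole-Hopf transformation, no explicit invariant measure and no small parameter. For $\g=0$ we prove that the roughness exponent is $1/2$, without any convexity of $H$. If $H$ is strictly convex in a quantitative sense, we prove that the height fluctuations are of order $t^{1/3}$ and the correlation length is of order $t^{2/3}$ for almost every slope, up to a logarithm in the lower bounds. The logarithm disappears when the growth velocity has nonzero curvature. The upper bounds hold for fractional derivatives of every order $0\le\g\le1$.
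\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long time behavior of the growth equation
\begin{align}\label{eq}
\d_th(t,x)=\d_x^2h(t,x)+H(\d_xh(t,x))+\d_x^\g\xi_\rho(t,x)
\end{align}
on $[0,\infty)\times\R$, with $0\le\g\le1$. Here $\xi_\rho$ is the spatial convolution of a space-time white noise $\xi$ with a fixed mollifier $\rho$, and $\d_x^\g=-(-\d_x^2)^{\g/2}$. The basic example is $H(q)=\lambda\sqrt{1+q^2}$, which describes growth in the normal direction. Kardar, Parisi and Zhang \cite{KPZ} started from this nonlinearity and kept only its quadratic part. They predicted fluctuations of order $|x|^{1/2}$ in space and $t^{1/3}$ in time, regardless of the details of the growth mechanism.

The theory of regularity structures \cite{reg} shows that the KPZ equation is robust in two ways. For $H(q)=q^2$ the mollifier can be removed if $\g<\f14$, as Hoshino \cite{Hos} proved. For rougher noise and weakened coupling, the nonlinearity generates a new white noise \cite{HaiVar,GT}. For $\g=0$ and a general $H$ multiplied by a vanishing constant, the solutions converge to the KPZ equation \cite{HQ,HX}. All these results rest on local subcriticality. At large scales the scaling works in the opposite direction. If we put $h^\delta(t,x)=\delta^{\f12}h(\delta^{-2}t,\delta^{-1}x)$, the nonlinear term of \eqref{eq} becomes
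\[\delta^{-\f32}H\bigl(\delta^{\f12}\d_xh^\delta\bigr),\]
and the coefficient of its quadratic part diverges like $\delta^{-\f12}$ as $\delta\to0$. Hence these results do not reach the prediction of \cite{KPZ} for a fixed $H$.

We prove the predicted exponents for a fixed $H$ and a fixed noise. Throughout the paper we make the following assumptions.
\begin{itemize}
\item $H\in C^2(\R)$ has bounded first and second derivatives. We set $\Lambda=\sup|H'|$.
\item $\rho\not\equiv0$ is smooth, symmetric, nonincreasing on $[0,\infty)$ and supported in $[-\f a2,\f a2]$. It is not normalized, so the strength of the noise is arbitrary.
\end{itemize}
Let $h^p$ be the solution of \eqref{eq} with $h^p(0,x)=px$, and set
\[V_t^p(x)=\E|h^p(t,x)-h^p(t,0)-px|^2.\]
The first theorem needs no convexity.

\begin{theo}\label{Theorem:space}
There exist $c,C>0$ such that the following hold for every $p\in\R$.
\begin{enumerate}
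\item Let $0\le\g\le1$. Then $V_t^p(x)\le C|x|$ for all $t\ge0$ and $x\in\R$, and the growth velocity $\bH(p)=\lim_{t\to\infty}t^{-1}\E h^p(t,0)$ exists.
\item Let $\g=0$. Then $\liminf_{t\to\infty}V_t^p(x)\ge c|x|$ for all $|x|\ge2a$.
\end{enumerate}
\end{theo}

For the main theorem we assume in addition that, for some $c_H>0$ and $m\ge0$,
\begin{align}\label{convex}
H''(q)\ge c_H(1+|q|)^{-m},\qquad q\in\R.
\end{align}
The function $\lambda\sqrt{1+q^2}$ with $\lambda>0$ satisfies this with $m=3$. Under \eqref{convex} the function $\bH$ is convex, so it is twice differentiable at almost every $p$, in the sense that it has a second order Taylor expansion there.

\begin{theo}\label{Theorem:main}
Assume \eqref{convex}. The constants $c,C,t_0>0$ below may depend on $p$.
\begin{enumerate}
\item Let $0\le\g\le1$. If $\bH$ is twice differentiable at $p$, then
\[\E|h^p(t,0)-t\bH(p)|^2\le Ct^{\f23},\qquad t\ge t_0.\]
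\item Let $\g=0$. For every $p\in\R$, $t\ge t_0$ and $|x|\ge2a$,
\[\Var h^p(t,0)\ge c\,\ell_t,\qquad V_t^p(x)\ge c\,(|x|\wedge\ell_t),\]
where $\ell_t=t^{\f23}(\log t)^{-10-2m}$. If $\bH''(p)$ exists and is nonzero, we can take $\ell_t=t^{\f23}$.
\end{enumerate}
\end{theo}

In particular, for $\g=0$ and almost every $p$ we have $\Var h^p(t,0)=t^{\f23+o(1)}$. Under the usual hypothesis of the KPZ theory, namely $0<\bH''(p)<\infty$, we obtain the full scaling form
\[\Var h^p(t,0)\asymp t^{\f23},\qquad V_t^p(x)\asymp|x|\wedge t^{\f23}.\]
Theorem \ref{Theorem:space} follows from Propositions \ref{Prop:increments} and \ref{Prop:velocity}. The two parts of Theorem \ref{Theorem:main} follow from Propositions \ref{Prop:upper} and \ref{Prop:lower}. We do not identify a limit law. We also do not treat $H$ of superlinear growth, the upper bound on the exceptional null set of slopes, or the lower bound for $\g>0$. For the last point, see Subsection \ref{Subsection:positive}.

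Let us compare this with earlier work. KPZ scaling for random Hamilton-Jacobi equations with a general convex Hamiltonian is part of the conjectural picture of Bakhtin and Khanin \cite{BK}. The exponents were proved for the stationary KPZ equation in \cite{BQS}, and for several lattice models in \cite{BS,BKS,LNS}. These proofs use an explicit invariant measure of product form. For conservation laws with a general flux and smooth noise, invariant measures were constructed in \cite{DDGLR}, but they are not explicit. For related models with a general nonlinearity, variance bounds of order $t/\log t$ were obtained in \cite{MN,Cha}.

Our starting point is an idea of Gu and Quastel \cite{GQ}; see also \cite{GQX}. For $H(q)=q^2$, they used the polymer representation to derive an integration by parts formula involving two paths. They applied It\^o's formula to the distance of the paths, observed a cancellation after the meeting time, and deduced the invariance of Brownian motion by removing the mollifier. We show that such a formula follows from translation invariance alone, with polymers replaced by the characteristics of the linearized equation, as in the adjoint method \cite{Eva}. For a fixed mollifier it yields two-sided inequalities, which take the place of an explicit invariant measure. A supersolution built from two solutions takes the place of the Cole-Hopf transformation. We also use the comparison of nearby slopes \cite{BS,BQS}, the path crossing argument \cite{CP}, and the shear invariance of the noise, which was applied to non-quadratic problems in \cite{BD}.

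The paper is organized in the following way. Section \ref{Section:notation} fixes notations and introduces the characteristics. In Section \ref{Section:ibp} we prove the integration by parts formula and estimate the spatial increments. Section \ref{Section:velocity} studies $\bH$. The upper and lower bounds of Theorem \ref{Theorem:main} are proved in Sections \ref{Section:upper} and \ref{Section:lower}.

\section{Notations and characteristics}\label{Section:notation}

The constants $c,C>0$ may change from line to line. Unless otherwise stated, they depend only on $H$, $\rho$ and $\g$. We write $\|\cdot\|_n$ for the norm of $L^n(\Omega)$, and $y_\pm=(\pm y)\vee0$.

\subsection{Noise}
The white noise $\xi$ is defined on $\R^2$. The function $\vp=\d_x^\g\rho$ is symmetric and all its derivatives belong to $L^2(\R)$. The forcing in \eqref{eq} is $\vp*\xi$, and its spatial covariance is $R=\vp*\vp=(-\d_x^2)^\g(\rho*\rho)$. The odd function $k=-R'$ satisfies
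\begin{align}\label{sign}
k\le0\ \text{ on }[a,\infty)\quad(0\le\g\le1),\qquad k\ge0\ \text{ on }[0,\infty)\quad(\g=0).
\end{align}
Indeed, $R$ vanishes on $[a,\infty)$ if $\g\in\{0,1\}$. If $0<\g<1$ and $x>a$, then $R(x)=-c_\g\int(\rho*\rho)(y)|x-y|^{-1-2\g}dy$ with $c_\g>0$, and this increases in $x$. The second assertion holds because a convolution of symmetric unimodal functions is symmetric unimodal.

\subsection{Solutions}
Let $\psi$ be the solution of \eqref{eq} with $H=0$ and $\psi(0,\cdot)=0$. Almost surely, $\psi$ and its $x$-derivatives are locally H\"older continuous and grow at most polynomially in $x$, locally uniformly in $t$. We say that $z$ is a \emph{solution with source} $S$ if $w=z-\psi$ is continuous, is $C^{1,2}$ for $t>0$, and satisfies
\[\d_tw=\d_x^2w+H(\d_xz)+S,\]
where $w$, $\d_xw$ and $S$ have polynomial growth. If $S=0$, we simply call $z$ a solution. Since $H$ is Lipschitz, Picard iteration in a polynomially weighted norm gives a unique global solution for each locally Lipschitz initial condition whose derivative has polynomial growth. The same iteration shows that $h^p(t,x)$ and $\d_xh^p(t,x)$ have moments of all orders. By uniqueness, $h^p(t,x)-px$ is obtained from $h^p(t,0)$ by translating the noise, so it is stationary in $x$.

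For $s\ge0$, let $h^{p,s}$ be the solution which starts from $px$ at time $-s$. Then $h^{p,0}=h^p$, and $h^{p,s}(t,\cdot)$ has the same law as $h^p(s+t,\cdot)$.

\subsection{Characteristics}
Fix $t>0$. For a measurable function $b$ with $|b|\le\Lambda$, which may depend on $\xi$, let $X^x$ solve
\begin{align}\label{sde}
dX_s=b(t-s,X_s)ds+\sqrt2\,d\beta_s,\qquad X_0=x,\qquad0\le s\le t.
\end{align}
Here $\beta$ is a Brownian motion independent of $\xi$. This equation has a unique strong solution, which is nondecreasing in $x$. We write $\bE$ for the expectation over such Brownian motions with $\xi$ fixed, and $\E$ for the total expectation. If $b=H'(\d_xh)$ for a solution $h$, we call $X^x$ the \emph{characteristic of $h$ from $(t,x)$}.

\begin{lemm}\label{Lemma:comparison}
Let $h$ be a solution and let $z$ be a solution with source $S$.
\begin{enumerate}
\item There exists a drift $b$ with $|b|\le\Lambda$ such that, for all $x$,
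\[(z-h)(t,x)=\bE\Bigl[(z-h)(0,X_t^x)+\int_0^tS(t-s,X_s^x)ds\Bigr].\]
\item If $H$ is convex, $S=0$ and $X$ is a characteristic of $h$, then $(z-h)(t-s,X_s)$ is a supermartingale under $\bE$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $H(\d_xz)-H(\d_xh)=b\,\d_x(z-h)$, where $b$ is an average of values of $H'$. If $H$ is convex, the left hand side is also at least $H'(\d_xh)\d_x(z-h)$. Both claims follow from It\^o's formula.
\end{proof}

The next estimate lets us discard sources which are rarely nonzero.

\begin{lemm}\label{Lemma:source}
Let $S$ and $b$ be random fields depending on $\xi$, with $|b|\le\Lambda$. For $t\ge1$,
\[\E\int_0^t|S(t-s,X_s^0)|ds\le Ct^2\sup_{s\le t,\,y\in\R}\|S(s,y)\|_2.\]
\end{lemm}

\begin{proof}
Given $\xi$, the density of $X_s^0$ is at most $C(1+s^{-\f12})$. This is the Gaussian upper bound \cite{Aro} for $s\le1$, and it extends to $s>1$ by the Markov property. We also have $\bE[1+|X_s^0|^2]\le Ct^2$. Hence the Schwarz inequality gives
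\[\bE|S(t-s,X_s^0)|\le Ct(1+s^{-\f14})\Bigl(\int_\R\f{S(t-s,y)^2}{1+y^2}dy\Bigr)^{\f12}.\]
It remains to take the expectation and integrate in $s$.
\end{proof}

We denote by $D$ the Malliavin derivative with respect to $\xi$ (see \cite{Nua}), and by $\langle\cdot,\cdot\rangle$ the inner product of $L^2(\R^2)$.

\begin{lemm}\label{Lemma:Malliavin}
The random variable $h^p(t,x)$ belongs to $\mathbb{D}^{1,2}$, has Gaussian tails, and has variance at most $R(0)t$. If $X^x$ is the characteristic of $h^p$ from $(t,x)$, then
\[D_{t-s,y}h^p(t,x)=\bE\,\vp(X_s^x-y),\qquad0\le s\le t,\]
and the derivative vanishes at other times.
\end{lemm}

\begin{proof}
Let $\chi\in C_c^\infty(\R^2)$. Replacing $\xi$ by $\xi+\e\chi$ adds the source $\e\,\vp*\chi$. By Lemma \ref{Lemma:comparison} (1), this changes $h^p(t,x)$ by
\[\e\,\bE\int_0^t(\vp*\chi)(t-s,X_s)ds,\]
where $X$ has some drift $b_\e$ with $|b_\e|\le\Lambda$. The modulus of this change is at most $|\e|\sqrt{R(0)t}\,\|\chi\|_{L^2}$. The solution and its $x$-derivative depend continuously on the forcing, so this bound extends to all $\chi\in L^2(\R^2)$. Thus $h^p(t,x)$ is Lipschitz in the Cameron-Martin directions, which gives the first sentence. The same continuity shows that $b_\e\to H'(\d_xh^p)$ pointwise as $\e\to0$. By Girsanov's theorem the laws of $X$ converge, and we obtain the formula.
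\end{proof}

\section{Integration by parts and spatial increments}\label{Section:ibp}

In this section $H$ need not be convex. Fix $p$ and $t$, and for $x\ge0$ set
\[F_x=h^p(t,x)-h^p(t,0)-px.\]
Note that $\E F_x=0$. Let $X^0$ and $X^x$ be characteristics of $h^p$ driven by independent Brownian motions. We define
\[\Delta_s=X_s^x-X_s^0,\qquad B(x)=\bE\int_0^tk(\Delta_s)ds.\]

\begin{prop}\label{Prop:ibp}
Let $\Phi(y)=y^2$ or $\Phi(y)=e^{\lambda y}$ with $\lambda\in\R$. Then
\[\f d{dx}\E\Phi(F_x)=\E[\Phi''(F_x)B(x)].\]
\end{prop}

\begin{proof}
Let $h^p(t,x)-px=\sum_nI_n(f_n^x)$ be the Wiener chaos expansion. The kernel $f_n^x$ is obtained from $f_n^0$ by replacing every spatial variable $y_i$ by $y_i-x$. By Lemma \ref{Lemma:Malliavin},
\[\sum_nn\,n!\,\|\d_{y_1}f_n^x\|_{L^2}^2=\E\|\d_yDh^p(t,x)\|_{L^2}^2\le t\|\vp'\|_{L^2}^2.\]
Let $G=\sum_nI_n(g_n)\in\mathbb{D}^{1,2}$. Since the kernels are symmetric, we have
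\begin{align}\label{translation}
\f d{dx}\E[G\,(h^p(t,x)-px)]=-\sum_nn\,n!\,(g_n,\d_{y_1}f_n^x)_{L^2}=-\E\langle DG,\d_yDh^p(t,x)\rangle.
\end{align}
Termwise differentiation is allowed because the series converges uniformly in $x$, by the Schwarz inequality.

The left hand side of \eqref{translation} is $\E[G\,\d_xF_x]$. We choose $G=\Phi'(F_x)$, so that $DG=\Phi''(F_x)(Dh^p(t,x)-Dh^p(t,0))$. Since $\d_y$ is antisymmetric, $Dh^p(t,x)$ is orthogonal to $\d_yDh^p(t,x)$. By Lemma \ref{Lemma:Malliavin}, the remaining term is
\[\langle Dh^p(t,0),\d_yDh^p(t,x)\rangle=-\bE\int_0^t\int_\R\vp(X_s^0-y)\vp'(X_s^x-y)\,dy\,ds=B(x).\qedhere\]
\end{proof}

Although $B(x)$ is an integral over $[0,t]$, it has a deterministic upper bound independent of $t$. Let $\tau$ be the first zero of $\Delta$, with $\tau=\infty$ if there is none. After time $\tau$ the two characteristics are exchangeable, by the strong Markov property. Hence
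\begin{align}\label{odd}
\bE\,\phi(\Delta_s)=\bE\,\phi(\Delta_{s\wedge\tau})
\end{align}
for every continuous odd function $\phi$ of at most linear growth. Let $g$ be the odd function determined by
\[g'(y)=\f12\int_y^\infty e^{\Lambda(z-y)}k_+(z)dz,\qquad y\ge0.\]
It is nondecreasing, and by \eqref{sign} it is constant on $[a,\infty)$.

\begin{prop}\label{Prop:bracket}
For $x\ge0$ we have $B(x)\le g(x)-\bE g(\Delta_t)\le g(x)$. If $\g=0$, then $B(x)\ge0$ for $x\ge0$, and $B(x)\ge e^{-2\Lambda a}(g(a)-\bE g(\Delta_t))$ for $x\ge a$.
\end{prop}

\begin{proof}
By \eqref{odd}, $B(x)=\bE\int_0^{t\wedge\tau}k(\Delta_s)ds$. The process $\Delta$ has quadratic variation $4s$ and a drift bounded by $2\Lambda$. On $[0,\infty)$ we have $g'\ge0$ and $2g''+2\Lambda g'=-k_+$. Thus It\^o's formula gives
\begin{align}\label{occupation}
\bE\int_0^{t\wedge\tau}k_+(\Delta_s)ds\le g(x)-\bE g(\Delta_{t\wedge\tau}).
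\end{align}
Since $\bE g(\Delta_t)=\bE g(\Delta_{t\wedge\tau})\ge0$, the upper bound follows.

Let $\g=0$. Then $B(x)\ge0$ by \eqref{sign}. Define $\tilde g$ like $g$, with $-\Lambda$ in place of $\Lambda$. Then $2\tilde g''-2\Lambda\tilde g'=-k$ on $[0,\infty)$, so It\^o's formula gives $B(x)\ge\tilde g(x)-\bE\tilde g(\Delta_{t\wedge\tau})$. For $x\ge a$ we have $\tilde g(x)=\tilde g(a)$. Finally $\tilde g'\ge e^{-2\Lambda a}g'$, and hence $\tilde g(a)-\tilde g(y)\ge e^{-2\Lambda a}(g(a)-g(y))$ for $y\ge0$.
\end{proof}

We collect the consequences. For $\delta>0$ and a continuous function $f$, we set
\[A_\delta(f;x)=\sup_{y\in\R}\bigl(|f(y)-f(x)|-\delta|y-x|\bigr).\]

\begin{prop}\label{Prop:increments}
The following hold with constants independent of $p$ and $t$.
\begin{enumerate}
\item $\E e^{\lambda F_x}\le e^{C\lambda^2x}$ and $\E e^{\lambda(\d_xh^p(t,x)-p)}\le e^{C\lambda^2}$ for all $\lambda\in\R$. In particular, $V_t^p(x)\le C|x|$.
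\item If $f(y)=h^p(t,y)-py$, then $\|A_\delta(f;x)\|_2\le C/\delta$ for all $x$ and $\delta$.
\item $\Var h^p(t,0)\le C(1+\E|X_t^0-y|)$ for all $y\in\R$.
\item If $\g=0$, there exists $c_0>0$ such that $\liminf_{t\to\infty}\E(F_x)_-\ge c_0\sqrt x$ for $x\ge2a$. In particular, $\liminf_{t\to\infty}V_t^p(x)\ge c_0^2x$.
\item If $\g=0$ and $x,r\ge2a$, then $V_t^p(x)\ge c\,\f{x\wedge r}r\,(V_t^p(r)-C)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Propositions \ref{Prop:ibp} and \ref{Prop:bracket} give $\f d{dx}\E e^{\lambda F_x}\le\lambda^2g(x)\E e^{\lambda F_x}$. Since $g(x)\le C(x\wedge1)$, we obtain $\E e^{\lambda F_x}\le e^{C\lambda^2(x^2\wedge x)}$. For the second bound, replace $\lambda$ by $\lambda/x$, let $x\downarrow0$, and use Fatou's lemma and stationarity.

(2) Let $U_j$ be the supremum of $|f(y)-f(x)|$ over $|y-x|\le2^j\delta^{-2}$. By (1) and Kolmogorov's criterion, $\|U_j\|_6\le C2^{j/2}/\delta$. We conclude from
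\[A_\delta(f;x)\le U_0+\sum_{j\ge0}(U_{j+1}-2^j/\delta)_+\le U_0+\sum_{j\ge0}4^{-j}\delta^2U_{j+1}^3.\]

For the remaining parts we write $V=V_t^p$ and $\Pi(x)=g(a)-\E g(\Delta_t)$. This function is nonnegative. It is nonincreasing because $X^x$ is nondecreasing in $x$. Propositions \ref{Prop:ibp} and \ref{Prop:bracket} give
\begin{align}\label{derivative}
V'(x)\le2\Pi(x)\quad(x\ge0),\qquad V'(x)\ge c\,\Pi(x)\ind_{x\ge a}\quad(x\ge0,\ \g=0).
\end{align}

(3) Translations of white noise are mixing, so $V(x)\to2\Var h^p(t,0)$ as $x\to\infty$. Hence $\Var h^p(t,0)\le\int_0^\infty\Pi(x)dx$. Under $\Pb$, the variables $X_t^x-x$ and $X_t^0$ have the same law. Therefore
\[\Pi(x)\le2g(a)\Pb(\Delta_t<a)\le4g(a)\Pb\Bigl(|X_t^0-y|>\f{x-a}2\Bigr),\]
and we integrate in $x$.

(4) Let $K>0$. The proof of \eqref{occupation} applies with $k_+$ replaced by any continuous, compactly supported function which dominates $\ind_{[0,K]}$. Thus the expected time which $\Delta$ spends in $[0,K]$ before $t\wedge\tau$ is at most a constant $C_K$. By \eqref{odd} and stationarity, $\E\Delta_{s\wedge\tau}=\E\Delta_s=x$. So the expected time spent in $(K,\infty)$ before $t\wedge\tau$ is at most $tx/K$. It follows that
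\[t\,\Pb(\tau>t)\le C_K+tx/K,\]
and hence $\Pb(\tau\le t)\to1$ as $t\to\infty$. We have $\Pi(x)\ge g(a)\Pb(\tau\le t)$ by \eqref{odd}, and $g(a)>0$. Therefore \eqref{derivative} gives $\liminf_tV(x)\ge c(x-a)$. By (1) we have $\E F_x^4\le Cx^2$, and H\"older's inequality gives
\[2\E(F_x)_-=\E|F_x|\ge V(x)^{\f32}(\E F_x^4)^{-\f12}.\]
This proves the claim.

(5) Since $V$ is nondecreasing, we may assume $x\le r$. By \eqref{derivative} and the monotonicity of $\Pi$,
\[V(x)\ge c\int_a^x\Pi\ge c\,\f{x-a}{r-a}\int_a^r\Pi\ge c\,\f x{2r}\Bigl(\f{V(r)}2-ag(a)\Bigr).\qedhere\]
\end{proof}

\section{The growth velocity}\label{Section:velocity}

\subsection{Existence}
We set $M(t,p)=\E h^p(t,0)$. For $s\ge0$, the profile $f(x)=h^{p,s}(0,x)-px$ is independent of the noise at positive times. It has constant mean $M(s,p)$, and Proposition \ref{Prop:increments} (2) applies to it.

\begin{prop}\label{Prop:velocity}
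The limit $\bH(p)=\lim_{t\to\infty}M(t,p)/t$ exists, is $\Lambda$-Lipschitz, and satisfies
\begin{align}\label{crude}
|M(t,p)-t\bH(p)|\le C\sqrt t,\qquad t\ge1.
\end{align}
If $H$ is convex, then $M(t,\cdot)$ and $\bH$ are convex, and
\begin{align}\label{superadditive}
M(s+t,p)-M(s,p)\ge M(t,p),\qquad M(t,p)\le t\bH(p).
\end{align}
\end{prop}

\begin{proof}
Let $t\ge1$ and let $f$ be as above. Any solution of \eqref{sde} satisfies $\bE|X_t^0|\le Ct$, so Lemma \ref{Lemma:comparison} (1) gives
\[|h^{p,s}(t,0)-f(0)-h^p(t,0)|\le A_\delta(f;0)+C\delta t.\]
With $\delta=t^{-\f12}$, we obtain $|M(s+t,p)-M(s,p)-M(t,p)|\le C\sqrt t$ for all $s\ge0$. By summation, the upper and lower limits of $M(s,p)/s$ lie within $Ct^{-\f12}$ of $M(t,p)/t$. This proves the existence of $\bH$ and \eqref{crude}. Lemma \ref{Lemma:comparison} (1) also gives $|h^p(t,0)-h^q(t,0)|\le\Lambda t|p-q|$.

Let $H$ be convex, and let $X$ be the characteristic of $h^p$ from $(t,0)$. By Lemma \ref{Lemma:comparison} (2),
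\[h^q(t,0)-h^p(t,0)\ge(q-p)\bE X_t,\qquad h^{p,s}(t,0)-h^p(t,0)\ge\bE f(X_t).\]
The first inequality shows that $p\mapsto h^p(t,0)$ is convex. In the second one $X_t$ is independent of $f$, so $\E f(X_t)=M(s,p)$. Hence $M(\cdot,p)$ is superadditive, and \eqref{superadditive} follows.
\end{proof}

This completes the proof of Theorem \ref{Theorem:space}.

\subsection{Two supersolutions}
From now on we assume \eqref{convex} and $t\ge3$. We fix $Q\ge4$ and allow the constants to depend on $Q$. By Proposition \ref{Prop:increments} (1), there exists $C_Q$ such that
\[\Pb\bigl(|\d_xh^p(s,x)|>C_Q\sqrt{\log t}\bigr)\le t^{-8}\]
for all $|p|\le Q$, $s\ge0$ and $x\in\R$. We set
\[\k=\k_t=\f12\min\{H''(q):|q|\le C_Q\sqrt{\log t}\},\]
so that $c(\log t)^{-\f m2}\le\k\le C$.

Let $u_1$ and $u_2$ be random fields, each having the one-point laws of some $\d_xh^p$ with $|p|\le Q$. We call a space-time point \emph{bad} if $|u_1|\vee|u_2|>C_Q\sqrt{\log t}$ there. If $\pi_1,\pi_2\ge0$ and $\pi_1+\pi_2=1$, then
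\begin{align}\label{gap}
\pi_1H(u_1)+\pi_2H(u_2)-H(\pi_1u_1+\pi_2u_2)\ge\k\pi_1\pi_2(u_1-u_2)^2(1-\ind_{\rm bad}).
\end{align}
The field $S_0=(1+u_1^2+u_2^2)\ind_{\rm bad}$ satisfies $\|S_0(s,y)\|_2\le Ct^{-2}$. Hence by Lemma \ref{Lemma:source}, for any drift bounded by $\Lambda$,
\begin{align}\label{bad}
\E\int_0^tS_0(t-s,X_s^0)ds\le C.
\end{align}

The first application says that the evolution almost commutes with maxima.

\begin{lemm}\label{Lemma:max}
Let $h_1$ and $h_2$ be solutions with deterministic affine initial conditions whose slopes lie in $[-Q,Q]$. Let $h$ be a solution with a possibly random initial condition such that $h(0,\cdot)\le(h_1\vee h_2)(0,\cdot)$. Then
\[\E\bigl(h(t,0)-(h_1\vee h_2)(t,0)\bigr)_+\le C/\k.\]
\end{lemm}

\begin{proof}
Set
\[z=\k^{-1}\log(e^{\k h_1}+e^{\k h_2}),\qquad\pi_i=e^{\k(h_i-z)},\qquad u_i=\d_xh_i.\]
The function $z-\psi$ is given by the same formula in terms of $h_1-\psi$ and $h_2-\psi$. By direct differentiation, $z$ is therefore a solution with source
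\[S=\pi_1H(u_1)+\pi_2H(u_2)-H(\pi_1u_1+\pi_2u_2)-\k\pi_1\pi_2(u_1-u_2)^2.\]
By \eqref{gap} we have $S\ge-CS_0$. Since $z(0,\cdot)\ge h(0,\cdot)$, Lemma \ref{Lemma:comparison} (1) and \eqref{bad} give $\E(h(t,0)-z(t,0))_+\le C$. Finally, $z\le h_1\vee h_2+\k^{-1}\log2$.
\end{proof}

The second application is a lower bound on the curvature of $\bH$. The equation \eqref{eq} is not Galilean invariant, but the shear invariance of the noise still gives an inequality.

\begin{prop}\label{Prop:curvature}
Uniformly in $|p|\le Q-1$ and sufficiently small $\delta>0$,
\[\bH(p+\delta)+\bH(p-\delta)-2\bH(p)\ge c\,\delta^2|\log\delta|^{-\f m2}.\]
\end{prop}

\begin{proof}
Let $t=\delta^{-6}$ and $\nu=2\k\delta$. Let $h_\pm$ solve \eqref{eq} with $H(q)$ replaced by $H(q)\mp\nu q$, starting from $(p\pm\delta)x$. Since $\xi(s,x\pm\nu s)$ is again a white noise, the field $h_\pm(s,x\pm\nu s)$ has the same law as $h^{p\pm\delta}(s,x)$. Hence
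\[\E h_\pm(t,0)=M(t,p\pm\delta)\mp\nu t(p\pm\delta).\]
Put $u_\pm=\d_xh_\pm$. The function $z=\f12(h_++h_-)$ starts from $px$, and it is a solution of the original equation with source
\[S=\f{H(u_+)+H(u_-)}2-H\Bigl(\f{u_++u_-}2\Bigr)-\f\nu2(u_+-u_-).\]
We have $\f\k4y^2-\f\nu2y\ge-\k\delta^2$ for all $y$. Thus \eqref{gap} with $(u_1,u_2)=(u_+,u_-)$ gives $S\ge-\k\delta^2-CS_0$. By Lemma \ref{Lemma:comparison} (1) and \eqref{bad}, $\E z(t,0)\ge M(t,p)-\k\delta^2t-C$. Since $\nu\delta=2\k\delta^2$, this means
\[\f{M(t,p+\delta)+M(t,p-\delta)}2-M(t,p)\ge\k\delta^2t-C.\]
We divide by $t$ and use \eqref{crude}. The error is at most $C\delta^3$, which is negligible compared with $\k\delta^2$.
\end{proof}

\section{Upper bound}\label{Section:upper}

Proposition \ref{Prop:increments} (3) bounds the variance by the spread of a characteristic. Conversely, Lemma \ref{Lemma:max} will bound this spread by the fluctuations at nearby slopes. The two estimates close if $\bH$ lies below a parabola.

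\begin{defi}
Fix $t\ge3$ and $0<\delta\le\k_t\wedge(\log t)^{-1}$. A slope $q$ with $|q|\le Q-3$ is \emph{regular at scale $\delta$} if, for some $v\in\R$,
\[t\bigl(\bH(q+\e)-\bH(q)-v\e\bigr)\le\delta^{-3}\e^2\qquad\text{for }|\e|\le3\delta\log t.\]
\end{defi}

Since $\bH$ is convex, it is then differentiable at $q$ and $v=\bH'(q)$.

\begin{prop}\label{Prop:upper}
Let $q$ be regular at scale $\delta$. For any $s\ge0$, let $X$ be the characteristic of $h^{q,s}$ from $(t,0)$. Then
\[\|h^q(t,0)-t\bH(q)\|_2\le C\delta^{-1},\qquad\E|X_t-t\bH'(q)|\le C\delta^{-2},\]
where $C$ is independent of $q$, $s$, $t$ and $\delta$.
\end{prop}

\begin{proof}
Set $v=\bH'(q)$ and
\[Y(\e)=h^{q+\e}(t,0)-t\bH(q)-vt\e,\qquad y(\e)=\E Y(\e),\qquad N(\eta)=\sup_{|\e|\le\eta}\|Y(\e)\|_2.\]
By Lemma \ref{Lemma:Malliavin} and Proposition \ref{Prop:velocity}, $N(2)\le Ct$. In Steps 1--3 we fix $\eta\in[\delta,\delta\log t]$ and let $|\e|\le\eta$.

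\emph{Step 1: the basic inequality.} Let $X$ be the characteristic of $h^{q+\e,s}$ from $(t,0)$, and let $f(x)=h^{q+\e,s}(0,x)-(q+\e)x$. Let $h$ be the solution with $h(0,x)=h^{q+\e,s}(0,x)+\f\eta2|x-vt|$. By Lemma \ref{Lemma:comparison} (2),
\[h(t,0)\ge h^{q+\e,s}(t,0)+\f\eta2\bE|X_t-vt|.\]
On the other hand,
\[h(0,x)-f(vt)-A_{\eta/2}(f;vt)\le\max_\pm\bigl((q+\e\pm\eta)x\mp\eta vt\bigr).\]
We apply Lemma \ref{Lemma:max} and Proposition \ref{Prop:increments} (2), and use $\eta\wedge\k\ge\delta$. This gives
\begin{multline}\label{basic}
M(s+t,q+\e)-M(s,q+\e)-t\bH(q)-vt\e+\f\eta2\E|X_t-vt|\\
\le\E[Y(\e+\eta)\vee Y(\e-\eta)]+C\delta^{-1}.
\end{multline}

\emph{Step 2: the variance.} For $s=0$, the left hand side of \eqref{basic} equals $y(\e)+\f\eta2\E|X_t-vt|$. Hence $\E|X_t-vt|\le C\delta^{-1}(N(2\eta)+\delta^{-1})$. By Proposition \ref{Prop:increments} (3),
\begin{align}\label{variance}
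\Sigma:=\sup_{|\e|\le\eta}\|Y(\e)-y(\e)\|_2\le C\Bigl(\delta^{-1}+\sqrt{N(2\eta)/\delta}\Bigr).
\end{align}

\emph{Step 3: the mean.} By \eqref{superadditive} and regularity,
\begin{align}\label{meanupper}
y(\e')\le9\delta^{-3}\eta^2\qquad\text{for }|\e'|\le3\eta.
\end{align}
We take $\e=0$ in \eqref{basic}, average over $s=0,t,\dots,(n-1)t$, and let $n\to\infty$. The average of $M(s+t,q)-M(s,q)$ tends to $t\bH(q)$, so that
\[0\le y(\eta)\vee y(-\eta)+2\Sigma+C\delta^{-1}.\]
Let $\e_0\in\{\eta,-\eta\}$ attain this maximum. Since $y$ is convex, $y(\e)\ge2y(\e_0)-y(2\e_0-\e)$. Together with \eqref{meanupper}, this gives $|y(\e)|\le C(\Sigma+\delta^{-3}\eta^2)$. Combining with \eqref{variance}, we obtain
\begin{align}\label{recursion}
N(\eta)\le C\Bigl(\delta^{-3}\eta^2+\sqrt{N(2\eta)/\delta}\Bigr).
\end{align}

\emph{Step 4: iteration.} Let $n_j=1+4^{-j}\delta N(2^j\delta)$, and let $J$ be the smallest integer with $2^J>\log t$. By \eqref{recursion}, $n_j\le C_1\sqrt{n_{j+1}}$ for $0\le j<J$, with some $C_1\ge1$. Since $2^J\delta\le2$, we have $n_J\le Ct$. Therefore
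\[n_0\le C_1^2(Ct)^{2^{-J}}\le C.\]
Thus $N(\delta)\le C\delta^{-1}$, which contains the first claim. For the second one, take $\e=0$ and $\eta=\delta$ in \eqref{basic}. By \eqref{superadditive}, we have $M(s+t,q)-M(s,q)-t\bH(q)\ge y(0)\ge-N(\delta)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:main} (1)]
Let $Q=|p|+4$. Since $\bH$ is Lipschitz and twice differentiable at $p$, there exists $K\ge1$ such that
\begin{align}\label{parabola}
\widetilde H(\e):=\bH(p+\e)-\bH(p)-\bH'(p)\e\le K\e^2\qquad\text{for all }\e\in\R.
\end{align}
Hence $p$ is regular at scale $(Kt)^{-\f13}$ for large $t$, and Proposition \ref{Prop:upper} applies.
\end{proof}

\section{Lower bound}\label{Section:lower}

We fix $p$ and $Q=|p|+4$. Except in Subsection \ref{Subsection:positive}, we assume $\g=0$.

\subsection{Crossing of characteristics}
We compare $h^p$ with a solution of slightly larger slope which started in the remote past, and which is therefore already rough. If their characteristics cross, this roughness is passed on to $h^p$.

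\begin{prop}\label{Prop:lower}
There exist $L\ge1$ and $\eta_0>0$, independent of $t$, with the following property. Let $p\le q_1<q_2$, let $q_1$ and $q_2$ be regular at the same scale $\delta$, and put $\eta=q_2-p$. If
\[\delta\le\eta\le\eta_0,\qquad t\bigl(\bH'(q_2)-\bH'(q_1)\bigr)\ge L\delta^{-2},\]
then $V_t^p(x)\ge c\,(|x|\wedge\eta^{-2})$ for all $|x|\ge2a$.
\end{prop}

\begin{proof}
Let $r=(c_0/2\eta)^2$, with $c_0$ from Proposition \ref{Prop:increments} (4). We have $r\le C\delta^{-2}$, and $r\ge2a$ if $\eta_0$ is small. For $s\ge0$, set $\hat h=h^{q_2,s}$ and $Z=\hat h-h^p$. Let $X$ be the characteristic of $h^p$ from $(t,r)$, and let $\hat X$ be that of $\hat h$ from $(t,0)$. They are driven by independent Brownian motions.

We first show that they are likely to cross. By Lemma \ref{Lemma:comparison} (1) and the monotonicity of \eqref{sde} in $x$, the difference $h^{q_1}-h^p$ is nondecreasing in $x$ at every time. Hence $H'(\d_xh^p)\le H'(\d_xh^{q_1})$. By the comparison theorem for one-dimensional SDEs, $X$ lies below the characteristic of $h^{q_1}$ from $(t,r)$ driven by the same Brownian motion. Proposition \ref{Prop:upper} and stationarity give
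\[\E\bigl(X_t-r-t\bH'(q_1)\bigr)_++\E|\hat X_t-t\bH'(q_2)|\le C\delta^{-2}.\]
By Markov's inequality,
\begin{align}\label{cross}
\Pb(\hat X_t<X_t)\le\f{r+C\delta^{-2}}{L\delta^{-2}}\le\f CL.
\end{align}

By Lemma \ref{Lemma:comparison} (2), $Z(t-u,X_u)$ is a supermartingale and $Z(t-u,\hat X_u)$ is a submartingale. We stop both when $X$ and $\hat X$ meet, at which time they are equal. If they do not meet, then $\hat X_t<X_t$. Here $Z(0,x)=\eta x+f(x)$ with $f(x)=\hat h(0,x)-q_2x$, so that $Z(0,y)-Z(0,x)\le A_\eta(f;x)$ for $y\le x$. Therefore
\[Z(t,r)-Z(t,0)\ge-\mathcal{R},\qquad\mathcal{R}=\bE\bigl[A_\eta(f;X_t)\ind_{\hat X_t<X_t}\bigr].\]
Since $X_t$ is independent of $f$, Proposition \ref{Prop:increments} (2), \eqref{cross} and the Schwarz inequality give $\E\mathcal{R}\le CL^{-\f12}\eta^{-1}$.

Let $F=h^p(t,r)-h^p(t,0)-pr$ and $\hat F=\hat h(t,r)-\hat h(t,0)-q_2r$. We have shown that $F\le\hat F+\eta r+\mathcal{R}$. We let $s\to\infty$ and apply Proposition \ref{Prop:increments} (4) to $\hat F$. Then
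\[\E F_-\ge c_0\sqrt r-\eta r-CL^{-\f12}\eta^{-1}=\Bigl(\f{c_0^2}4-CL^{-\f12}\Bigr)\eta^{-1}.\]
If $L$ is large, this gives $V_t^p(r)\ge c\,r$. For small $\eta_0$, the claim follows from Proposition \ref{Prop:increments} (5) and the symmetry of $V_t^p$.
\end{proof}

\subsection{Choice of the slopes}
By stationarity we have $V_t^p(x)\le4\Var h^p(t,0)$ for all $x$. So Theorem \ref{Theorem:main} (2) follows once we find, for all large $t$, slopes $q_1$ and $q_2$ as in Proposition \ref{Prop:lower} with $q_2-p\le C\ell_t^{-1/2}$. In both cases below we find regular slopes by touching $\bH$ from above with a parabola.

\begin{proof}[Proof of Theorem \ref{Theorem:main} (2) when $\bH''(p)>0$]
We use the notation of \eqref{parabola}. There exists $c_1>0$ such that $\widetilde H(\e)\ge c_1\e^2$ for small $\e$. Let $l=L't^{-\f13}$ with a large constant $L'$, and let $\eta$ be a maximizer of
\[\e\mapsto\widetilde H(\e)-9K(\e-l)^2.\]
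The maximum is at least $\widetilde H(l)\ge0$. By \eqref{parabola} we obtain $3|\eta-l|\le|\eta|$, that is, $\f34l\le\eta\le\f32l$. For large $t$, both $q_1=p$ and $q_2=p+\eta$ are regular at scale $\delta=(9Kt)^{-\f13}$. By convexity,
\[t\bigl(\bH'(q_2)-\bH'(q_1)\bigr)\ge t\,\widetilde H(\eta)/\eta\ge\f34c_1L't^{\f23}.\]
If $L'$ is large enough, this exceeds $L\delta^{-2}$, and $\eta\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:main} (2) for general $p$]
Let $\mu$ be the second derivative of $\bH$ in the sense of distributions. It is a measure of total mass at most $2\Lambda$. Let $l_0=t^{-\f13}(\log t)^{5+m}$ and $I_0=[p,p+l_0]$, and let $I_{n+1}$ be the closed middle third of $I_n$. We set
\[l_n=3^{-n}l_0,\qquad x_n=t\,l_n^2\,\mu(I_n).\]
Let $n_*$ be the smallest integer with $(3/2)^{n_*}\ge\log t$. Then $3^{n_*}\le C(\log t)^3$. By Proposition \ref{Prop:curvature}, for large $t$ and $n\le n_*$,
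\begin{align}\label{xn}
x_n\ge c\,t\,l_n^3(\log t)^{-\f m2}\ge c(\log t)^6.
\end{align}
We claim that $x_{n+1}\ge4Lx_n^{2/3}$ for some $n<n_*$. Otherwise, since $x_0\le t$, we would have
\[x_{n_*}\le(4L)^3t^{(2/3)^{n_*}}\le e(4L)^3,\]
which contradicts \eqref{xn} for large $t$. We fix such an $n$.

Let $H_n$ be $\bH$ minus its chord over $I_n$. The oscillation of $H_n$ on $I_n$ is at most $\mu(I_n)l_n$. Let $K=144\mu(I_n)/l_n$, and let $z_1<z_2$ be the midpoints of the two outer thirds of $I_n$. Let $q_i$ maximize $H_n(q)-K(q-z_i)^2$ over $I_n$. Then $|q_i-z_i|\le l_n/12$. Hence $q_1$ and $q_2$ lie on opposite sides of $I_{n+1}$, at distance at least $l_n/12$ from the endpoints of $I_n$. By maximality,
\[\bH(q_i+\e)\le\bH(q_i)+\bH'(q_i)\e+K\e^2\qquad\text{for }|\e|\le l_n/12.\]
Let $\delta=(Kt)^{-\f13}=l_n(144x_n)^{-\f13}$. By \eqref{xn}, we have $3\delta\log t\le l_n/12$ for large $t$. So $q_1$ and $q_2$ are regular at scale $\delta$, and $\delta\le q_2-p\le l_0$. Finally, since $36>144^{2/3}$,
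\[t\bigl(\bH'(q_2)-\bH'(q_1)\bigr)\ge t\mu(I_{n+1})=9\,l_n^{-2}x_{n+1}\ge36L\,l_n^{-2}x_n^{\f23}\ge L\delta^{-2}.\]
Thus Proposition \ref{Prop:lower} applies, and $l_0^{-2}=\ell_t$.
\end{proof}

\begin{rem}
Let $0<\bH''(p)<\infty$, and let $X$ be the characteristic of $h^p$ from $(t,0)$. Theorem \ref{Theorem:main} (2) together with Propositions \ref{Prop:increments} (3) and \ref{Prop:upper} shows that $\E|X_t-t\bH'(p)|\asymp t^{\f23}$. This is the counterpart for \eqref{eq} of the wandering exponent of directed polymers.
\end{rem}

\subsection{The case $\g>0$}\label{Subsection:positive}
For $\g>0$ we have $\int R=0$, and $k$ changes sign on $(0,\infty)$. The negative part of $k$ only helps in the upper bounds, but the lower bound of Proposition \ref{Prop:bracket} is lost. In fact Theorem \ref{Theorem:space} (2) is false for $\g>0$ and $H=0$. Any roughness of order $|x|^{\f12}$ must therefore be generated by the nonlinearity, as happens at weak coupling in \cite{HaiVar,GT}.

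Our proof of the lower bound on $\Var h^p(t,0)$ needs $\g=0$ only through Proposition \ref{Prop:increments} (4). Hence this bound extends to any $\g\in(0,1]$ for which $\liminf_{t\to\infty}V_t^q(x)\ge cx$ holds for all large $x$, uniformly in $q$ near $p$. We expect this under \eqref{convex}, but we have not proved it.

\end{document}
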